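\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{lmm}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfntn}[thrm]{Definition}
\newtheorem{rmrk}[thrm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dn}{\partial_{\mathbf n}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fo}{\mathfrak o}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Null-controllability for almost every coupling]{Null-controllability of coupled parabolic equations in arbitrary geometry: no minimal time for almost every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $n$ parabolic equations with arbitrary positive diffusion coefficients on a bounded smooth domain of $\R^d$, $d\ge2$. One scalar control acts on the first equation, either on an arbitrary open part of the boundary or in an arbitrary open subset. The first component acts on the others only in a prescribed open set $O$, which may be small and far from the control. We prove that for almost every smooth coupling, in the sense of prevalence, the system is null controllable at every time $T>0$. No geometric control condition, product structure, sign condition or arithmetic condition is required. The same holds for cascades of any length with mutually disjoint coupling domains. Exceptional couplings exist in every domain, and the result is false for $d=1$. The proof rests on a quantitative unique continuation property across the boundary of $O$, which fails for particular couplings but holds almost surely.
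\end{abstract}

\maketitle

\section{Introduction and main results}

We study the controllability of coupled parabolic equations in several space dimensions, by one scalar force acting on the boundary or away from the coupling. Let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected open set of class $C^\infty$, and let $\Gamma\subset\partial\Omega$ and $\omega\subset\Omega$ be nonempty open sets. For $T>0$ we consider the boundary control problem
\begin{equation}\label{bdry}
\left\{\begin{aligned}
&\partial_ty=D\Delta y+A(x)y&&\text{in }(0,T)\times\Omega,\\
&y=B1_\Gamma u&&\text{on }(0,T)\times\partial\Omega,\\
&y(0)=y_0&&\text{in }\Omega,
\end{aligned}\right.
\end{equation}
and the distributed control problem
\begin{equation}\label{dist}
\left\{\begin{aligned}
&\partial_ty=D\Delta y+A(x)y+B1_\omega u&&\text{in }(0,T)\times\Omega,\\
&y=0&&\text{on }(0,T)\times\partial\Omega,\\
&y(0)=y_0&&\text{in }\Omega.
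\end{aligned}\right.
\end{equation}
Here $n\ge2$, $D=\operatorname{diag}(\nu_1,\dots,\nu_n)$ with $\nu_k>0$, and
\begin{equation}\label{AB}
A=\begin{pmatrix}a_{11}&a_{12}&\cdots&a_{1n}\\ q_2&a_{22}&\cdots&a_{2n}\\ \vdots&\vdots&&\vdots\\ q_n&a_{n2}&\cdots&a_{nn}\end{pmatrix},\qquad B=\begin{pmatrix}1\\0\\ \vdots\\0\end{pmatrix},
\end{equation}
with real entries in $C^\infty(\overline\Omega)$. The control reaches $y_2,\dots,y_n$ only through the \emph{coupling} $q=(q_2,\dots,q_n)$. We fix a nonempty open set $O\subset\Omega$ of class $C^\infty$, the \emph{coupling domain}, and take each $q_k$ in the Fr\'echet space
\[
\cQ(O)=\{f\in C^\infty(\overline\Omega):\ f=0\text{ in }\Omega\setminus O\}.
\]
The choice $O=\Omega$ is allowed.

For $y_0\in H^{-1}(\Omega;\R^n)$ and a square integrable $u$, each system has a unique solution by transposition in $C^0([0,T];H^{-1}(\Omega;\R^n))$. We use the usual notions.
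\begin{enumerate}
\item The system is \emph{approximately controllable} at time $T$ if, for each $y_0$, the reachable states $y(T)$ are dense in $H^{-1}(\Omega;\R^n)$.
\item It is \emph{null controllable} at time $T$ if, for each $y_0$, some control gives $y(T)=0$.
\end{enumerate}

A single heat equation is null controllable at any time from any $\omega$ or $\Gamma$ \cite{FI,LR}. For systems, Carleman estimates give the same conclusion when the couplings are active inside $\omega$; see \cite{GBdT} for cascades and \cite{LM} for star and tree couplings. They do not apply directly to \eqref{bdry}, nor to \eqref{dist} when $\omega\cap O=\emptyset$, because the equations cannot then be used to eliminate the unobserved components. These two situations are central open problems of the subject \cite{survey}.

In dimension one they have been treated by the moment method, starting with \cite{FGT}, and a positive \emph{minimal time} of null controllability may appear. In \cite{JFA14} it is caused by condensation of eigenvalues, and in \cite{JMAA16} by the coupling function, in particular when its support is disjoint from the control domain. Samb \cite{Samb} considered \eqref{bdry} on $(0,\pi)$ with $n=2$, $a_{kl}=0$, different diffusion coefficients and a variable coupling. Using the block moment method of \cite{BBM}, he expressed the minimal time through oscillatory integrals of the coupling, and showed that it can take any value in $[0,+\infty]$.

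For $d\ge2$, the known null controllability results in these two situations need special geometries. Those of \cite{AL,Ala} are deduced from the wave equation. They require equal diffusion coefficients, couplings of constant sign, and the geometric control condition for both the control and the coupling domains. Those of \cite{BBGBO,BO,cyl} concern cylinders or rectangles and use separation of variables. In general domains there are results on approximate controllability \cite{KdT,Olive}. To our knowledge, no null controllability result was available for \eqref{bdry} with arbitrary $\Omega$ and $\Gamma$, or for \eqref{dist} with arbitrary disjoint $\omega$ and $O$.

We show that, in every geometry, both problems have a positive answer for almost every coupling. The main step is a local property: almost surely, if the first component of an adjoint state is very small on the outer side of $\partial O$, then all its components are small near $\partial O$. It holds because a boundary of positive dimension carries many independent perturbations of $q$, while the local solutions of a parabolic system form a set of small entropy.

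Several ideas come from other fields. That an irregular contrast must radiate is a principle of scattering theory \cite{BPS,CV}. Comparing the size of a net with a small ball probability is standard for random matrices \cite{RV}. Our entropy bound iterates interior estimates as in \cite{BH}. The search for points of controlled growth near a hypersurface is in the spirit of \cite{Log}, and the final summation is a variant of the telescoping argument of \cite{Mil}.

The paper is organized as follows. The rest of this section states the results. Section~\ref{s2} proves the almost sure unique continuation property. Section~\ref{s3} derives the controllability results and gives two negative ones. The Appendix contains the proof of a classical Carleman estimate in the form that we use.

We understand ``almost every'' in the sense of prevalence \cite{HSY}. A subset of a Fr\'echet space $X$ is \emph{shy} if it is contained in a Borel set $\mathcal N$ for which there is a random element $Z$, with values in a compact subset of $X$, such that $\mathbb P(x+Z\in\mathcal N)=0$ for every $x\in X$. A property holds for \emph{almost every} $x$ if it holds outside a shy set. Countable unions of shy sets are shy, and the complement of a shy set is dense. In finite dimension, shy sets are the sets of Lebesgue measure zero.

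\begin{thrm}\label{T1}
Let $d\ge2$. Fix $\Omega$, $O$, $D$ and the coefficients $a_{kl}$ in \eqref{AB}. For almost every $q\in\cQ(O)^{n-1}$ the following holds, for all nonempty open sets $\Gamma\subset\partial\Omega$ and $\omega\subset\Omega$.
\begin{enumerate}
\item Systems \eqref{bdry} and \eqref{dist} are null controllable and approximately controllable at every time $T>0$.
\item For each $\gamma>0$ there is $C>0$ such that, for $0<T\le1$, the null control can be chosen with
\[
\|u\|_{L^2}\le C\exp\big(C/T^{1+\gamma}\big)\|y_0\|_{H^{-1}}.
\]
\end{enumerate}
\end{thrm}

Our second result concerns cascades, in which the control must cross several coupling domains in succession.

\begin{thrm}\label{T2}
Let $d\ge2$, and let $O_2,\dots,O_n\subset\Omega$ be nonempty open sets of class $C^\infty$ with pairwise disjoint closures. Replace \eqref{AB} by
\[
Ay=(0,\ q_2y_1,\ q_3y_2,\ \dots,\ q_ny_{n-1})^{\mathsf T},\qquad B=(1,0,\dots,0)^{\mathsf T}.
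\]
Then, for any $D$, the conclusions of Theorem~\ref{T1} hold for almost every $q\in\cQ(O_2)\times\dots\times\cQ(O_n)$.
\end{thrm}

\begin{rmrk}\label{rem}
\begin{enumerate}
\item For $n=2$ and $a_{kl}=0$, system \eqref{bdry} is the multi-dimensional version of the system of \cite{Samb}. Its minimal time is thus zero for almost every coupling, whatever the domain and the ratio $\nu_1/\nu_2$.
\item Fix $\Gamma$ or $\omega$ in Theorem~\ref{T1}. The proof shows that any $q$ can be made null controllable by adding nonnegative functions that are arbitrarily small in $C^\infty$ and supported near one point of $\overline O$.
\item ``Almost every'' cannot be replaced by ``every nonzero'', and $d\ge2$ cannot be omitted; see Section~\ref{neg}. We do not characterize the exceptional couplings, and we do not know whether $\gamma=0$ is allowed.
\end{enumerate}
\end{rmrk}

After reversing time, the adjoint problem is
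\begin{equation}\label{adj}
\partial_t\theta=D\Delta\theta+A(x)^{\mathsf T}\theta\ \text{ in }\Omega,\qquad\theta=0\ \text{ on }\partial\Omega.
\end{equation}
For the matrix \eqref{AB}, its first equation reads
\begin{equation}\label{first}
\partial_t\theta_1=\nu_1\Delta\theta_1+a_{11}\theta_1+\sum_{k\ge2}q_k\theta_k.
\end{equation}
The observation is $\cC\theta=\nu_1\dn\theta_1|_\Gamma$ for \eqref{bdry}, and $\cC\theta=\theta_1|_\omega$ for \eqref{dist}. We write $\|\cC\theta\|_J$ for its $L^2$ norm on $J\times\Gamma$ or $J\times\omega$, and $\|\cdot\|$ for the norm of $L^2(\Omega)$. The following duality is classical (see \cite{FGT,survey}).

\begin{prpstn}\label{dual}
System \eqref{bdry}, or \eqref{dist}, is null controllable at time $T$ with $\|u\|_{L^2}\le C_T\|y_0\|_{H^{-1}}$ if and only if
\[
\|\theta(T)\|_{H^1_0}\le C_T\|\cC\theta\|_{(0,T)}
\]
for all solutions of \eqref{adj} with $\theta(0)\in H^1_0$. It is approximately controllable at time $T$ if and only if $\|\cC\theta\|_{(0,T)}=0$ implies $\theta(0)=0$.
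\end{prpstn}

Since \eqref{adj} has the backward uniqueness property, null controllability implies approximate controllability.

\section{Unique continuation across the boundary of the coupling domain}\label{s2}

In this section $A$ is given by \eqref{AB}. We freely use the standard interior and boundary regularity estimates for parabolic systems with smooth coefficients and diagonal principal part.

\subsection{Some preliminary results}

\begin{dfntn}
An \emph{edge} consists of a ball $B_0=B(x_0,R_0)$ and a smooth hypersurface $S\ni x_0$, with signed distance function $s$ smooth near $\overline{B_0}$, such that $\{s>0\}\cap B_0\subset O$ and one of the following holds:
\[
\text{(I)}\quad B_0\subset\Omega,\qquad\qquad\text{(II)}\quad\Omega\cap B_0=\{s>0\}\cap B_0.
\]
\end{dfntn}

For $z=(t,x)$ we set $Q_\rho(z)=(t-\rho^2,t+\rho^2)\times(B(x,\rho)\cap\overline\Omega)$. A \emph{solution} in such a cylinder is a smooth function that satisfies the equations \eqref{adj} there and vanishes on the part of $\partial\Omega$ that the cylinder contains. With $b=4d+7$, we use the parameters
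\begin{equation}\label{par}
\rho_j=2^{-j},\qquad L_j=j^{-b},\qquad\vartheta_j=L_j^4,\qquad r_j=\rho_j\vartheta_j,\qquad\eps_j=e^{-j^2}.
\end{equation}
For a cylinder $Q$ centered on $\R\times S$, the size of $\theta_1$ on the outer side is measured by
\[
\fe_j(\theta;Q)=\sup_{Q\cap\{s\le-r_j\}}|\theta_1|\ \text{ in case (I)},\qquad
\fe_j(\theta;Q)=\sup_{Q\cap\{s=0\}}|\dn\theta_1|\ \text{ in case (II)}.
\]
The goal of this section is the following result.

\begin{prpstn}\label{local}
Fix an edge. Almost every $q\in\cQ(O)^{n-1}$ has the following property. For each $\kappa>0$ there is $j_0$ such that, for $j\ge j_0$, $z\in\R\times(S\cap B(x_0,R_0/8))$ and every bounded solution $\theta$ in $Q_{4\rho_j}(z)$,
\begin{equation}\label{locineq}
\sup_{Q_{\rho_j}(z)}|\theta|\le\kappa\sup_{Q_{4\rho_j}(z)}|\theta|+\eps_j^{-2}\,\fe_j\big(\theta;Q_{4\rho_j}(z)\big).
\end{equation}
\end{prpstn}

We need two lemmas. For the first one, let $\widehat\Omega=(\Omega-\xi_0)/\rho$, where $\xi_0\in S\cap B(x_0,R_0/4)$ and $\rho$ is small, and let $\widehat Q(R)$ be the cylinder of radius $R$ centered at the origin for the domain $\widehat\Omega$.

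\begin{lmm}\label{entropy}
Let $V(x)$ be a smooth matrix, and let $\mathcal X$ be the set of solutions of $\partial_t\theta=D\Delta\theta+V\theta$ in $\widehat Q(1)$ that vanish on $\partial\widehat\Omega$ and satisfy $|\theta|\le1$. For every integer $m\ge1$, $\mathcal X$ is the union of at most $\exp(Cm^{2d+3})$ classes of diameter at most $2^{-m}$ in $L^\infty(\widehat Q(1/2))$. The constant $C$ is uniform in $\xi_0$, $\rho$, and $V$ in a bounded set of $C^\infty$.
\end{lmm}

\begin{proof}
Put $h=1/(2m)$ and let $1/2+h\le R\le1$. A solution bounded by $1$ in $\widehat Q(R)$ has first derivatives bounded by $Ch^{-2}$ in $\widehat Q(R-h/2)$. Record its values, up to an error $1/8$, on a $ch^2$-net of $\widehat Q(R-h)$. This splits these solutions into at most $\exp(Ch^{-2(d+1)})$ classes of diameter at most $1/2$ on $\widehat Q(R-h)$. In each class, subtract a fixed member and multiply by $2$. We obtain solutions bounded by $1$ in $\widehat Q(R-h)$. Starting from $R=1$ and repeating the operation $m$ times gives the result.
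\end{proof}

\begin{lmm}\label{multi}
Let $N\in\R^d$ be a unit vector. There are $h_0,\dots,h_d\in C^\infty(\R^d)$, harmonic outside $B(-4N,1)$, such that
\[
h_0(0)=1,\quad\nabla h_0(0)=0,\qquad h_l(0)=0,\quad\partial_ih_l(0)=\delta_{il}\quad(1\le i,l\le d),
\]
and $|\nabla^ih_l(y)|\le C(1+|y|)^{-d-2-i}$ for $i\le2$, with $C$ independent of $N$.
\end{lmm}

\begin{proof}
Let $E$ be the fundamental solution of $\Delta$. The functions $\partial^\alpha E(\cdot+4N)$, $|\alpha|\ge4$, have the required decay. If their $1$-jets at $0$ did not span $\R^{1+d}$, there would be $(a,v)\ne0$ such that all derivatives of order at least $4$ of $aE+v\cdot\nabla E$ vanish at $4N$. By analyticity this function would be a polynomial on $\R^d\setminus\{0\}$, which is false. So suitable finite combinations have the prescribed jets, and we cut them off inside $B(-4N,1)$. Uniformity in $N$ follows by rotation.
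\end{proof}

\subsection{A random coupling}

Fix a radial function $\phi\in C_c^\infty(B(0,1/2))$ with $0\le\phi\le1$ and $\phi\not\equiv0$. For large $j$, let $\Xi_j$ be a maximal $L_j\rho_j$-separated subset of $S\cap B(x_0,R_0/2)$. For $\xi\in\Xi_j$ put $N_\xi=\nabla s(\xi)$. Define $Z=(Z_2,\dots,Z_n)$ by
\begin{equation}\label{Z}
Z_k(x)=\sum_{j\ge j_1}\eps_j\sum_{\xi\in\Xi_j}\sigma_{k,j,\xi}\,\phi\Big(\frac{x-\xi}{r_j}-N_\xi\Big),
\end{equation}
where $j_1$ is large and the $\sigma_{k,j,\xi}$ are independent and uniform on $\{0,1\}$. For fixed $j$ the bumps have disjoint supports, contained in $\{s>0\}\cap B_0\subset O$. Since $\sum_j\eps_jr_j^{-l}<\infty$ for every $l$, the series takes its values in a compact subset of $\cQ(O)^{n-1}$.

Let $c_0>0$, $k\in\{2,\dots,n\}$ and $\xi_0\in\Xi_j\cap B(x_0,R_0/4)$. We denote by $\mathcal B(c_0,j,k,\xi_0)$ the set of couplings $q$ for which there is a solution $\theta$ in $Q=Q_{\rho_j}(0,\xi_0)$ with
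\begin{equation}\label{bad}
|\theta|\le1,\qquad\fe_j(\theta;Q)\le\eps_j^2,\qquad|\theta_k(0,\xi_0)|+\rho_j|\nabla\theta_k(0,\xi_0)|\ge c_0.
\end{equation}
Bounded families of solutions are locally compact in $C^1$, so this set is closed.

\begin{lmm}\label{prob}
Let $q^0\in\cQ(O)^{n-1}$ and $c_0>0$. For all large $j$, uniformly in $k$ and $\xi_0$,
\[
\mathbb P\big(q^0+Z\in\mathcal B(c_0,j,k,\xi_0)\big)\le e^{-j^2}.
\]
\end{lmm}

\begin{proof}
We omit the index $j$ in \eqref{par}, and condition on all the variables in \eqref{Z} except $\sigma=(\sigma_{k,j,\xi})_{\xi\in\Xi_j}$. The constants below may depend on $q^0$ and $c_0$, but not on $j$, $\xi_0$ or the conditioning. We change variables by $(t,x)\mapsto(t/\rho^2,(x-\xi_0)/\rho)$ and keep the same letters. The points $\xi$ are now $L$-separated, and the system becomes
\begin{equation}\label{resc}
\partial_t\theta=D\Delta\theta+V\theta+\alpha\,p_\sigma\theta_kB,\qquad
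\alpha=\rho^2\eps,\qquad p_\sigma(x)=\sum_\xi\sigma_\xi\,\phi\Big(\frac{x-\xi}{\vartheta}-N_\xi\Big).
\end{equation}
The matrix $V$ does not depend on $\sigma$. Both $V$ and $\alpha p_\sigma$ are uniformly bounded in every $C^l$. We call $\sigma$ \emph{bad} if the corresponding coupling lies in $\mathcal B(c_0,j,k,\xi_0)$. For each bad $\sigma$ we choose a solution $\theta^\sigma$ in $\widehat Q(1)$ satisfying \eqref{bad}.

\smallskip
\emph{Step 1: sorting the bad configurations.} Let $v^\sigma$ solve
\[
\partial_tv=D\Delta v+Vv+\alpha1_{\widehat Q(1)}\,p_\sigma\theta^\sigma_kB\quad\text{in }(-1,1)\times\widehat\Omega,
\]
with zero initial and boundary data. The Dirichlet heat semigroup maps $L^{2d/3}$ into $L^\infty$ with norm at most $Ct^{-3/4}$, and at most $CL^{1-d}$ bumps meet $B(0,1)$. By the Duhamel formula and Gronwall's lemma,
\[
\|v^\sigma\|_{L^\infty}\le C\alpha\,(L^{1-d}\vartheta^d)^{3/(2d)}\le C\alpha\,\vartheta^{3/2}L^{-3/2}.
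\]
The function $\theta^\sigma-v^\sigma$ is bounded by $2$ and solves a system in $\widehat Q(1)$ that does not depend on $\sigma$. Apply Lemma~\ref{entropy} with $m=4j^2$. The bad configurations are divided into at most $\exp(Cj^{4d+6})$ classes, such that any $\sigma,\sigma'$ in the same class satisfy
\begin{equation}\label{close}
\|\theta^\sigma-\theta^{\sigma'}\|_{L^\infty(\widehat Q(1/2))}\le\eps^2+C\alpha\vartheta^{3/2}L^{-3/2}\le C'\alpha\vartheta^{3/2}L^{-3/2}.
\end{equation}

\emph{Step 2: a class determines many coordinates.} The $\theta^\sigma$ are uniformly bounded in $C^2(\widehat Q(1/2))$. Hence there are $c_1\in(0,1/8)$ and $\chi\in C_c^\infty(-c_1,c_1)$, with $\chi\ge0$ and $\int\chi=1$, both independent of $\sigma$, such that $g(x)=\int\chi(t)\theta^\sigma_k(t,x)\,dt$ satisfies
\begin{equation}\label{jet}
|g(x)|+|\nabla g(x)|\ge c_0/2\qquad\text{for }|x|\le c_1.
\end{equation}
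Let $I$ be the set of points $\xi$ with $|\xi|\le c_1/2$. We claim that two configurations $\sigma,\sigma'$ in the same class coincide on $I$, if $j$ is large.

Suppose that $\sigma_\xi\ne\sigma'_\xi$ for some $\xi\in I$. By \eqref{resc}, $U=\theta^\sigma-\theta^{\sigma'}$ satisfies
\begin{equation}\label{diff}
(\partial_t-\nu_1\Delta)U_1=\alpha(p_\sigma-p_{\sigma'})\theta^\sigma_k+f,\qquad|f|\le C|U|.
\end{equation}
Put $a=\xi+\vartheta N_\xi$. Let $\zeta\in C_c^\infty(B(0,1/2))$ be equal to $1$ on $B(0,1/4)$, and let $h$ be one of the functions of Lemma~\ref{multi} for $N=N_\xi$. We test \eqref{diff} against
\[
w(t,x)=\chi(t)\,h\Big(\frac{x-a}{\vartheta}\Big)\,\zeta\Big(\frac{x-\xi}{L}\Big).
\]
The support of $w$ meets only the bump centered at $a$. The first term on the right of \eqref{diff} therefore contributes
\[
\pm\alpha\vartheta^d\int\phi(y)h(y)g(a+\vartheta y)\,dy
=\pm\alpha\vartheta^d\Big(c_2h(0)g(a)+c_3\vartheta\,\nabla h(0)\cdot\nabla g(a)+O(\vartheta^2)\Big).
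\]
Here $c_2,c_3>0$ depend only on $\phi$; we used that $\phi$ is radial and that $h$ is harmonic on its support. By \eqref{jet}, one of the choices $h_0,\dots,h_d$ makes this quantity at least $c\,\alpha\vartheta^{d+1}$ in absolute value.

We now bound the other terms. We have $\|w\|_{L^1}+\|\partial_tw\|_{L^1}\le C\vartheta^d$. The function $\Delta w$ is supported in two spatial regions.
\begin{itemize}
\item In the annulus $L/4\le|x-\xi|\le L/2$, its $L^1$ norm is at most $C\vartheta^{d+2}L^{-4}\le C\vartheta^d$.
\item In the ball $B(\xi-3\vartheta N_\xi,\vartheta)$, its $L^1$ norm is at most $C\vartheta^{d-2}\le C$. This ball lies on the outer side, at distance at least $\vartheta$ from $S$.
\end{itemize}
In case (I), $|U_1|\le2\eps^2$ in that ball, and integration by parts produces no boundary term. In case (II), the ball lies outside $\widehat\Omega$, and the only boundary term is $\nu_1\iint w\,\dn U_1=O(\eps^2)$. With \eqref{close} we obtain in both cases
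\[
c\,\alpha\vartheta^{d+1}\le C\alpha\vartheta^{d+3/2}L^{-3/2}+C\eps^2,
\qquad\text{hence}\qquad
c\le CL^{1/2}+C\eps\rho^{-2}\vartheta^{-d-1}.
\]
The right-hand side tends to $0$ as $j\to\infty$. This proves the claim.

\smallskip
\emph{Step 3: counting.} By maximality of $\Xi_j$, and because $d\ge2$, we have $\#I\ge cL^{1-d}\ge cj^{4d+7}$. Each class has conditional probability at most $2^{-\#I}$. Thus $\sigma$ is bad with conditional probability at most $\exp(Cj^{4d+6}-c'j^{4d+7})\le e^{-j^2}$.
\end{proof}

\subsection{Proof of Proposition \ref{local}}

Consider the Borel set
\[
\mathcal N=\bigcup_{m\ge1}\ \limsup_{j\to\infty}\ \bigcup_{k,\xi_0}\mathcal B(1/m,j,k,\xi_0).
\]
Since $\#\Xi_j\le C(2^jj^b)^{d-1}$, Lemma~\ref{prob} and the Borel--Cantelli lemma give $\mathbb P(q^0+Z\in\mathcal N)=0$ for every $q^0$. So $\mathcal N$ is shy.

Let $q\notin\mathcal N$, and suppose that \eqref{locineq} fails for some $\kappa$ and a sequence $j\to\infty$. After normalization, there are centers $z_j$ and solutions $\theta^j$ such that
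\[
\sup_{Q_{4\rho_j}(z_j)}|\theta^j|=1,\qquad\sup_{Q_{\rho_j}(z_j)}|\theta^j|>\kappa,\qquad\fe_j\big(\theta^j;Q_{4\rho_j}(z_j)\big)<\eps_j^2.
\]
Rescale around $z_j$ by $\rho_j$. Along a subsequence, the rescaled hypersurfaces converge to a hyperplane $H$. The rescaled solutions converge locally in $C^1$, up to the boundary in case (II), to a solution $\theta$ of $\partial_t\theta=D\Delta\theta$. It is defined in the cylinder of radius $4$, or in half of it, and it does not vanish identically in the closed cylinder of radius $1$.

The component $\theta_1$ has zero Cauchy data on $H$. Indeed it vanishes on one side of $H$ in case (I), and $\theta_1=\dn\theta_1=0$ on $H$ in case (II).

Let $k\ge2$. Each point of $H$ in the cylinder of radius $2$ is a limit of rescaled points $(t,\xi_0)$ with $\xi_0\in\Xi_j$ and $Q_{\rho_j}(t,\xi_0)\subset Q_{4\rho_j}(z_j)$. The system is autonomous and $q\notin\mathcal N$. Hence, for every $m$, the last condition in \eqref{bad} with $c_0=1/m$ fails at these points when $j$ is large. It follows that $\theta_k$ and $\nabla\theta_k$ vanish on this part of $H$.

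By Holmgren's theorem and analyticity in $x$, $\theta$ vanishes in the cylinder of radius $2$. This is a contradiction.\qed

\section{Null-controllability results}\label{s3}

\subsection{Some preliminary results}

We say that a smooth function $\varphi$ satisfies (H) on a compact set if, on this set,
\begin{equation}\tag{H}
\nabla\varphi\ne0,\qquad\nabla^2\varphi(\xi,\xi)+\nabla^2\varphi(\nabla\varphi,\nabla\varphi)>0\quad\text{whenever }|\xi|=|\nabla\varphi|.
\end{equation}
The following Carleman estimate is proved in Appendix~\ref{app}.

\begin{lmm}\label{carl}
Let $\mathcal O\subset\R^d$ be a bounded open set, let $\varphi_0$ satisfy {\rm(H)} on $\overline{\mathcal O}$, and let $\nu,C_0>0$. There are $c,K_0>0$ with the following property. Let $0<\delta\le1$, $K\ge K_0/\delta$ and $W(t,x)=K\varphi(x)+K\zeta(t/\delta)$, where $\|\varphi-\varphi_0\|_{C^4(\overline{\mathcal O})}\le c$ and $\|\zeta\|_{C^2([-1,1])}\le C_0$. Then
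\[
cK^{3/2}\|e^Wv\|_{L^2}\le\|e^W(\partial_t-\nu\Delta)v\|_{L^2}
\]
for all $v$ compactly supported in $(-\delta,\delta)\times\mathcal O$ with $v,\partial_tv,\nabla^2v\in L^2$.
\end{lmm}

Bounded terms of order zero can be absorbed by the left-hand side. Summing over the components, the lemma thus applies to \eqref{adj}.

We also use two facts from \cite{FI} (see \cite{FCZ} for the dependence on time).
\begin{itemize}
\item If $U$ is a bounded connected smooth open set and $\omega_2\Subset U$ is a ball, there is a smooth $\eta_0$, positive in $U$ and zero on $\partial U$, with $\nabla\eta_0\ne0$ on $\overline U\setminus\omega_2$. For large $\mu$, the function $e^{\mu\eta_0}-1$ then satisfies (H) on $\overline U\setminus\omega_2$.
\item For any ball $\omega_0\subset\Omega$, the solutions of \eqref{adj} satisfy
\begin{equation}\label{full}
\|\theta(t+\ell)\|\le Ce^{C/\ell}\|\theta\|_{L^2((t,t+\ell)\times\omega_0)},\qquad0<\ell\le1.
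\end{equation}
Here \emph{all} components are observed, and the estimate follows by adding the scalar global Carleman inequalities.
\end{itemize}

We fix a countable family of edges, whose centers $x_0$ are dense in each of the following sets:
\begin{itemize}
\item the set $O$, with $S$ a hyperplane (case (I));
\item the set $\partial O\cap\Omega$, with $S=\partial O$ (case (I));
\item the set of points of $\partial\Omega$ near which $O$ coincides with $\Omega$, with $S=\partial\Omega$ (case (II)).
\end{itemize}
We call $q$ \emph{good} if the conclusion of Proposition~\ref{local} holds for all these edges. Almost every $q$ is good.

To a control domain we associate one edge of the family, as follows.
\begin{enumerate}
\item[(a)] Distributed control, $\omega\cap O\ne\emptyset$. We take $x_0\in\omega\cap O$.
\item[(b)] Distributed control, $\omega\cap O=\emptyset$. Let $U_0$ be a component of $\Omega\setminus\overline O$ that meets $\omega$. As $\Omega$ is connected, $\partial U_0\cap\Omega$ is a nonempty relatively open part of $\partial O$. We take $x_0$ in it.
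\item[(c)] Boundary control, $\Gamma\not\subset\overline O$. We proceed as in (b), with a component $U_0$ of $\Omega\setminus\overline O$ that contains a neighborhood in $\Omega$ of a point of $\Gamma\setminus\overline O$.
\item[(d)] Boundary control, $\Gamma\subset\overline O$. Since $O$ is smooth, it coincides with $\Omega$ near $\Gamma$. We take $x_0\in\Gamma$.
\end{enumerate}

\subsection{An interpolation inequality}

\begin{prpstn}\label{interp}
Let $q$ be good, and let $x_0$ be associated with $\omega$ or $\Gamma$ as above. For every sufficiently small $R>0$ there is a ball $\omega_0\subset\Omega\cap B(x_0,R)$ such that, for each $\eta>0$, the following holds with some $\lambda_0>0$. Let $0<\delta\le1$ and $\lambda\ge\lambda_0/\delta$. Let $\theta\in C^\infty([-\delta,\delta]\times\overline\Omega;\R^n)$ vanish on $\partial\Omega$, satisfy \eqref{first} in $\Omega$, and satisfy all the equations \eqref{adj} in $\Omega\cap B(x_0,2R)$. Then
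\begin{equation}\label{int}
\|\theta(0)\|_{L^\infty(\omega_0)}\le e^{-\lambda}\|\theta\|_{C^4([-\delta,\delta]\times\overline\Omega)}+e^{\lambda^{1+\eta}}\|\cC\theta\|_{(-\delta,\delta)}.
\end{equation}
\end{prpstn}

\begin{proof}
We normalize $\|\theta\|_{C^4}=1$ and take $\eta<1$. Let $K\ge K_0/\delta$, where $K_0$ is large depending on $\eta$, and put
\[
\tau=K^{-1-\eta},\qquad K'=K^{1+2\eta}.
\]
Let $\fo$ be the $C^2$ norm of $\cC\theta$ on $(-\delta,\delta)\times\omega'$ or $(-\delta,\delta)\times\Gamma'$. Here $\omega'\Subset\omega$ is a ball and $\Gamma'\Subset\Gamma$ is a coordinate ball. They are centered at $x_0$ in cases (a) and (d). In case (b), $\omega'\Subset U_0$. In case (c), $U_0$ contains a neighborhood in $\Omega$ of $\overline{\Gamma'}$.

\smallskip
\emph{Step 1: a weighted bound from a thin layer.} For large $\mu$, both functions $\mp s+\mu s^2-|x-x_0|^2$ satisfy (H) at $x_0$, hence on $\overline B(x_0,R)$ if $R\le1/4$ is small. We also require $4R\mu\le1$ and $16R\le R_0$. Take $\chi_0\in C_c^\infty(B(x_0,2R);[0,1])$ equal to $1$ on $B(x_0,R)$, and set
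\[
\Phi(t,x)=-K\Big(\chi_0(x)\big(|s|-\mu s^2\big)+|x-x_0|^2+\frac{t^2}{\delta^2}\Big),\qquad
\cG(a)=\Big\{|x-x_0|^2+\frac{t^2}{\delta^2}<a^2\Big\}.
\]
Then $\Phi\le0$, and $\Phi\le-KR^2/4$ outside $\cG(R/2)$. Since $|\nabla\Phi|\le CK$ and $|\partial_t\Phi|\le CK^2$, the oscillation of $\Phi$ on parabolic cylinders of radius $1/K$ is bounded. Define
\[
M=e^{-KR^2/4}+\sup\big\{e^\Phi|\theta|:\ (t,x)\in\cG(R/2),\ x\in\overline\Omega,\ |s(x)|\le\tau\big\}.
\]
We claim that, for some $N$ independent of $K$ and $\delta$,
\begin{equation}\label{A}
e^\Phi(|\theta|+|\nabla\theta|)\le K^NM\qquad\text{in }(-\delta,\delta)\times\Omega.
\end{equation}
Outside $\cG(R/2)$ this follows from the normalization. Work on one side $\{\pm s>0\}$, with only the sign $+$ in case (II). Apply Lemma~\ref{carl} with $W=\Phi$ to $\chi\theta$, where $\chi$ is supported in $\cG(R)\cap\{\pm s>\tau/4\}$ and equals $1$ on $\cG(3R/4)\cap\{\pm s>\tau/2\}$.

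The derivatives of $\chi$ are bounded by powers of $K$. They are supported outside $\cG(3R/4)$ or in $\{\tau/4\le|s|\le\tau/2\}$. On the latter set, $e^\Phi(|\theta|+|\nabla\theta|)\le CM/\tau$, by the definition of $M$ and interior estimates on cylinders of radius $\tau/8$. Hence $\|e^\Phi\chi\theta\|_{L^2}$ is at most $M$ times a power of $K$. Interior estimates on cylinders of radius $\tau/8$ turn this into a pointwise bound on $\cG(R/2)\cap\{|s|\ge\tau\}$. Gradient estimates on cylinders of radius $1/K$ then give \eqref{A}.

\smallskip
\emph{Step 2: the first component on the outer side.} Let $z=(t,x)\in\cG(R/2)$ with $x\in\overline\Omega$ and $|s(x)|\le\tau$. Let $z_1=(t,x_1)$, where $x_1$ is the projection of $x$ on $S$. We claim that
\begin{equation}\label{B}
e^{\Phi(z)}\,\fe_j\big(\theta;Q_{4\rho_j}(z_1)\big)\le e^{-K^{\eta/2}}M+e^{CK'}\fo
\qquad\text{whenever }\tau<\rho_j\le\frac1{4K}.
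\end{equation}
In cases (a) and (d) the left-hand side is at most $C\fo$, and there is nothing to prove.

In case (b), choose a bounded connected smooth open set $U\subset U_0$ that coincides with $\{s<0\}$ near $x_0$ and contains the closure of a ball $\omega_1\subset\omega'$. Put $v=\theta_1$.

In case (c), choose $U$ in the same way near $x_0$, with $U\cap\Omega\subset U_0$, but let it cross $\partial\Omega$ through $\Gamma'$. That is, $\overline U\cap\partial\Omega\subset\Gamma'$, and $U$ contains the closure of a ball $\omega_1$ outside $\overline\Omega$. Multiplying $\dn\theta_1$ by the signed distance to $\partial\Omega$ and by a cutoff, we get a function $F$ supported near $\Gamma'$, with $\|F\|_{C^2}\le C\fo$, that has the same Cauchy data as $\theta_1$ near $\overline U\cap\partial\Omega$. Put $v=\theta_1-F$ in $\Omega$ and $v=0$ outside $\Omega$.

In both cases $q=0$ in $U\cap\Omega$. So $\partial_tv$ and $\nabla^2v$ are bounded in $(-\delta,\delta)\times U$, and \eqref{first} and \eqref{A} give there
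\[
|(\partial_t-\nu_1\Delta)v|\le C|v|+C\fo,\qquad e^\Phi(|v|+|\nabla v|)\le K^NM+C\fo.
\]
Moreover $|v|+|\nabla v|\le C\fo$ in $\omega_1$. These choices do not depend on $R$. For small $R$, the ball $B(x_0,2R)$ does not meet $\omega_1$, and in this ball $U=\{s<0\}$ and $v=\theta_1$. In particular $\Phi$ is smooth on $\overline U$.

Let $\omega_2\Subset\omega_1$ be a ball, and let $\varphi_1=e^{\mu'\eta_0}-1$ satisfy (H) on $\overline U\setminus\omega_2$. It is comparable to $\operatorname{dist}(x,\partial U)$. Let $\zeta\ge0$ be smooth, zero on $[-1/2,1/2]$, and at least $\max\varphi_1$ outside $[-3/4,3/4]$. Since $K/K'$ is small, Lemma~\ref{carl} applies, with parameter $K'$, to the weight
\[
W=\Phi+K'\big(\varphi_1(x)-\zeta(t/\delta)\big).
\]
We use it for $\chi v$, where $\chi$ has compact support in $(-\delta,\delta)\times(U\setminus\overline{\omega_2})$ and
\[
\chi=1\quad\text{if }|t|\le3\delta/4,\ \ x\notin\omega_1,\ \ \operatorname{dist}(x,\partial U)\ge1/K'.
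\]
If $|t|\ge3\delta/4$ or $\operatorname{dist}(x,\partial U)\le1/K'$, then $W\le\Phi+C$. Everywhere $W\le CK'$. Therefore
\[
\|e^W\chi v\|_{L^2}\le K^{N'}M+e^{CK'}\fo.
\]

For the indices $j$ in \eqref{B} we have $r_j\ge r:=c\tau(\log K)^{-4b}$, and $K'r=cK^\eta(\log K)^{-4b}$. On $\cG(R)\cap\{s\le-r/2\}$ we have $\chi=1$ and $W\ge\Phi+cK'r$, and $\theta_1$ solves a homogeneous scalar equation. Interior estimates on cylinders of radius $r/4$ give
\[
e^\Phi|\theta_1|\le K^{N''}e^{-cK'r}M+e^{CK'}\fo\qquad\text{on }\cG(3R/4)\cap\{s\le-r\}.
\]
This implies \eqref{B} for large $K$.

\smallskip
\emph{Step 3: absorption.} Choose $\kappa\le1/2$ such that $\kappa^{\eta\log_4K}\le K^{-N-1}$; this choice does not depend on $K$. Let $z$ and $z_1$ be as in Step~2, and let $j_+$ be the largest integer with $\rho_{j_+}>\tau$. Then $z\in Q_{\rho_{j_+}}(z_1)$.

Apply \eqref{locineq} at $z_1$ with $j=j_+,j_+-2,j_+-4,\dots$, as long as $4\rho_j\le1/K$. There are at least $\eta\log_4K-3$ such indices. They all exceed $j_0$ if $K$ is large, and they satisfy $\eps_j^{-2}\le e^{C\log^2K}$. We obtain
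\[
|\theta(z)|\le CK^{-N-1}\sup_{Q_{1/K}(z_1)}|\theta|+2e^{C\log^2K}\max_j\fe_j\big(\theta;Q_{4\rho_j}(z_1)\big).
\]
Multiply by $e^{\Phi(z)}$, use \eqref{A} and \eqref{B}, and take the supremum over $z$:
\[
M\le e^{-KR^2/4}+CK^{-1}M+2e^{C\log^2K}\big(e^{-K^{\eta/2}}M+e^{CK'}\fo\big).
\]
For large $K$ this gives $M\le2e^{-KR^2/4}+e^{CK'}\fo$.

Let $\omega_0$ be a ball in $\Omega\cap B(x_0,R^2/32)$. There $\Phi(0,\cdot)\ge-KR^2/16$, so \eqref{A} yields
\[
\|\theta(0)\|_{L^\infty(\omega_0)}\le e^{-KR^2/8}+e^{CK'}\fo.
\]
Finally, interpolation between $L^2$ and $C^3$ gives $\fo\le C\varrho+C\varrho^{-C}\|\cC\theta\|_{(-\delta,\delta)}$ for $0<\varrho\le\delta$. Take $\varrho=\exp(-K^{1+3\eta})$ and $K=16\lambda/R^2$. We obtain \eqref{int} with $4\eta$ in place of $\eta$, which is enough since $\eta$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Let $q$ be good, let $\theta$ solve \eqref{adj}, and let $0<\ell\le1$. By parabolic smoothing,
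\begin{equation}\label{smooth}
\|\theta\|_{C^4([\ell/8,\ell]\times\overline\Omega)}\le C\ell^{-C}\|\theta(0)\|.
\end{equation}
Apply Proposition~\ref{interp} with $\delta=\ell/8$ around each time in $[\ell/4,3\ell/4]$, and then \eqref{full} on this interval. We have lost a factor $Ce^{C/\ell}$, which is absorbed by doubling $\lambda$ and decreasing $\eta$. After a translation in time, the result reads as follows. For each $\eta>0$ there is $\lambda_0$ such that
\begin{equation}\label{key}
\|\theta(t+\ell)\|\le e^{-\lambda}\|\theta(t)\|+e^{\lambda^{1+\eta}}\|\cC\theta\|_{(t,t+\ell)},\qquad t\ge0,\quad0<\ell\le1,\quad\lambda\ge\lambda_0/\ell.
\end{equation}

Let $a>1$ and $\eta=1/(2a)$, and set
\[
\ell_i=\lambda_0i^{-a},\qquad t_i=\sum_{m\ge i}\ell_m,\qquad w_i=\exp(-i^{a+1/2}).
\]
Since $(i+1)^{a+1/2}-i^{a+1/2}=O(i^{a-1/2})$, we have $2w_i^2e^{-2i^a}\le w_{i+1}^2$ for large $i$. So \eqref{key} with $\lambda=i^a$ gives
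\[
w_i^2\|\theta(t_i)\|^2\le w_{i+1}^2\|\theta(t_{i+1})\|^2+2\|\cC\theta\|_{(t_{i+1},t_i)}^2.
\]
Given $T\in(0,1]$, choose a large $i_0\le CT^{-1/(a-1)}$ with $t_{i_0}\le T/2$. Summing over $i\ge i_0$ yields
\[
\|\theta(t_{i_0})\|\le\sqrt2\,w_{i_0}^{-1}\|\cC\theta\|_{(0,T)}.
\]
By smoothing on $(t_{i_0},T)$,
\[
\|\theta(T)\|_{H^1_0}\le C\exp\Big(CT^{-\frac{a+1/2}{a-1}}\Big)\|\cC\theta\|_{(0,T)}.
\]
The exponent of $1/T$ tends to $1$ as $a\to\infty$. Proposition~\ref{dual} proves the theorem for $T\le1$, and therefore for all $T$.\qed

\smallskip
For a fixed control domain, the proof uses a single edge. Starting the series \eqref{Z} at a large index $j_1$, with $R_0$ small, gives point (2) of Remark~\ref{rem}.

\subsection{Proof of Theorem \ref{T2}}

The adjoint system is now
\[
\partial_t\theta_{k-1}=\nu_{k-1}\Delta\theta_{k-1}+q_k\theta_k\quad(2\le k\le n),\qquad\partial_t\theta_n=\nu_n\Delta\theta_n.
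\]
For almost every $q$, each $q_k$ is good for the $2\times2$ system with diffusion coefficients $\nu_{k-1},\nu_k$, coupling domain $O_k$ and $a_{il}=0$. Fix such a $q$. The pair $(\theta_{k-1},\theta_k)$ satisfies the first equation of that system in $\Omega$. It satisfies both equations near $\overline{O_k}$, because $q_{k+1}$ vanishes there when $k<n$.

We may therefore apply Proposition~\ref{interp}, with $R$ small and $\delta=\ell/(8n)$, successively for $k=2,\dots,n$. For $k=2$ the observation is $\cC\theta$. For $k>2$ it is $\theta_{k-1}$, on the ball produced by the previous step.

Estimates of the form \eqref{int} can be composed. Indeed, use the earlier one with $\lambda'=\lambda^{1+\eta}+\lambda$ in place of $\lambda$. This only replaces $1+\eta$ by $(1+\eta)^2$ in the exponent, up to constants. With \eqref{smooth}, we find balls $\omega_1,\dots,\omega_n$ such that, for each $\eta>0$ and $\lambda\ge\lambda_0/\ell$,
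\[
\sum_k\|\theta_k\|_{L^\infty((\ell/4,3\ell/4)\times\omega_k)}\le e^{-\lambda}\|\theta(0)\|+e^{\lambda^{1+\eta}}\|\cC\theta\|_{(0,\ell)}.
\]

By \eqref{full} for one equation and the Duhamel formula, a Dirichlet solution of $\partial_tv-\nu\Delta v=f$ satisfies
\[
\|v(t+\ell')\|\le Ce^{C/\ell'}\big(\|v\|_{L^2((t,t+\ell')\times\omega_k)}+\|f\|_{L^2((t,t+\ell')\times\Omega)}\big).
\]
Divide $(\ell/4,3\ell/4)$ into $n$ equal intervals, and apply this inequality to $\theta_n,\theta_{n-1},\dots,\theta_1$ on the successive intervals. At each stage the source has already been estimated, up to time $\ell$, by the previous stage and the energy inequality. We obtain \eqref{key}, and conclude as in the proof of Theorem~\ref{T1}.\qed

\subsection{The negative controllability results}\label{neg}

The two elementary examples below justify point (3) of Remark~\ref{rem}.

\smallskip
\emph{Exceptional couplings exist in every geometry.} Let $n=2$ and $a_{kl}=0$. Let $f>0$ be the first Dirichlet eigenfunction of $-\Delta$ in $\Omega$, with eigenvalue $\mu_1$. For any nonzero $\psi\in C_c^\infty(O)$, put
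\[
q_2=-\frac{\nu_1\Delta\psi+\nu_2\mu_1\psi}{f}\in C_c^\infty(O)\setminus\{0\}.
\]
Then $\theta=e^{-\nu_2\mu_1t}(\psi,f)$ solves \eqref{adj}, and $\theta_1$ is compactly supported in $O$. Hence \eqref{bdry} is not approximately controllable for any $\Gamma$, and neither is \eqref{dist} when $\omega\cap O=\emptyset$.

\smallskip
\emph{Theorem \ref{T1} fails in dimension one.} Let $\Omega=(0,\pi)$, $\Gamma=\{0\}$, $n=3$, $D=\mathrm{Id}$ and $a_{kl}=0$. Given any $q$, choose $(c_2,c_3)\ne0$ such that $\int_0^\pi(c_2q_2+c_3q_3)\sin^2x\,dx=0$. The solution of
\[
\psi''+\psi=-(c_2q_2+c_3q_3)\sin x,\qquad\psi(0)=\psi'(0)=0,
\]
then vanishes at $\pi$. So $\theta=e^{-t}(\psi,c_2\sin x,c_3\sin x)$ is a nonzero solution of \eqref{adj} with $\cC\theta=0$. No coupling makes this system approximately controllable.

\appendix
\section{Proof of Lemma \ref{carl}}\label{app}

By (H), there are a smooth function $\mu(x)$ and a constant $c_1>0$ such that, for all $\varphi$ close to $\varphi_0$,
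\[
\nabla^2\varphi\ge-\mu\,\mathrm{Id},\qquad\nabla^2\varphi(\nabla\varphi,\nabla\varphi)\ge\mu|\nabla\varphi|^2+c_1.
\]
By density we may assume that $v$ is smooth. Put $w=e^Wv$. Then $e^W(\partial_t-\nu\Delta)v=\mathsf Sw+\mathsf Aw$, where
\[
\mathsf S=-\nu\Delta-\nu|\nabla W|^2-\partial_tW,\qquad\mathsf A=\partial_t+2\nu\nabla W\cdot\nabla+\nu\Delta W
\]
are respectively symmetric and antisymmetric. Since $\partial_t\nabla W=0$, integration by parts gives
\begin{align*}
2\langle\mathsf Sw,\mathsf Aw\rangle&=\iint4\nu^2\nabla^2W(\nabla w,\nabla w)+\big(4\nu^2\nabla^2W(\nabla W,\nabla W)-\nu^2\Delta^2W+\partial_t^2W\big)w^2,\\
\nu\iint\mu|\nabla w|^2&=\iint\mu\,w\,\mathsf Sw+\Big(\nu\mu|\nabla W|^2+\mu\,\partial_tW+\frac\nu2\Delta\mu\Big)w^2.
\end{align*}
Combining these identities, with all norms taken in $L^2((-\delta,\delta)\times\mathcal O)$,
\[
\|\mathsf Sw+\mathsf Aw\|^2\ge\|\mathsf Sw\|^2-CK\|w\|\,\|\mathsf Sw\|+\Big(4\nu^2c_1K^3-\frac{CK^2}{\delta}-\frac{CK}{\delta^2}\Big)\|w\|^2.
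\]
If $K\ge K_0/\delta$ with $K_0$ large, the right-hand side is at least $2\nu^2c_1K^3\|w\|^2$.\qed

\end{document}
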